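\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Word Maps, Height Functions and Equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a word which is not a proper power has a geometrically irreducible generic fibre on every simply connected simple algebraic group of large enough rank, in every characteristic, and that it takes every regular element as a value. It follows that in each fixed large rank such a word is almost uniformly distributed on the finite groups of Lie type, which a proper power never is. The proof assembles a product of transfer matrices out of up steps and down steps and degenerates it to Steinberg's cross-section.
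\end{abstract}

\maketitle

\section{Introduction}

Our subject is the equation $w(x_1,\ldots,x_r)=g$ in a simple algebraic group. A word $w$ in the free group $F_r$ gives, for any group $G$, a \emph{word map} $w\colon G^r\to G$. We call $w$ a \emph{proper power} if $w=v^m$ for some $v\in F_r$ and $m\geq2$; this includes $w=1$. A proper power has a visible reason to behave badly, since a general matrix has many $m$-th roots. Our main result says that in large rank nothing else can make the generic fibre reducible. Recall that $g\in G$ is \emph{regular} if the dimension of its centralizer is the rank of $G$. In $\SL_n$ these are the matrices with a cyclic vector.

\begin{thm}\label{thm:main}
Suppose that $w\in F_r$ is not a proper power. There is a number $l_0(w)$ such that the following hold for every simply connected simple algebraic group $G$ of rank at least $l_0(w)$, over an algebraically closed field $K$ of any characteristic.
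\begin{enumerate}
\item The generic fibre of $w\colon G^r\to G$ is geometrically irreducible.
\item Every regular element of $G(K)$ is a value of $w$. In particular, the complement of the image has codimension at least $3$.
\end{enumerate}
\end{thm}

For a finite group $Q$, let $P_w(g)$ be the probability that $w$ takes the value $g$ at a uniformly random point of $Q^r$. The word is \emph{almost uniform} on a family of finite groups if
\[ d_w(Q)=\sum_{g\in Q}\Bigl|P_w(g)-\frac1{|Q|}\Bigr| \]
tends to $0$ as $|Q|\to\infty$ in the family.

\begin{corollary}\label{cor:uniform}
Suppose that $w$ is not a proper power and fix $l\geq l_0(w)$. For every simply connected, absolutely simple group $G$ of absolute rank $l$ over $\F_q$, split or not,
\[ d_w(G(\F_q))=O_{w,l}(q^{-1/2}). \]
The same bound holds for the finite simple group obtained by dividing by the centre.
\end{corollary}

In type $A$ the construction works over any field, and we get actual solutions.

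\begin{corollary}\label{cor:SL}
Suppose that $w$ is not a proper power and $n>l_0(w)$. Let $E$ be $\mathbb R$, a non-archimedean local field, or a finite field that is large enough in terms of $w$ and $n$. Then every regular element of $\SL_n(E)$ is a value of $w$ on $\SL_n(E)$.
\end{corollary}

\begin{rmk}
The hypothesis on $w$ cannot be weakened. Let $w=v^m$, let $G$ be split with Weyl group $W$, and let $q\equiv1\pmod m$ be large. The regular elements of split tori make up a proportion of about $1/|W|$ of $G(\F_q)$. An $m$-th root of such an element lies in the same torus, so only a fraction of about $m^{-l}$ of them can be values of $w$. Thus, in any fixed large rank, \emph{a word is almost uniform if and only if it is not a proper power}. Simple connectedness is needed as well: for $n$ even and $q$ odd, the values of $x^2y^2$ on $\mathrm{PGL}_n(\F_q)$ lie in a subgroup of index $2$.
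\end{rmk}

\section{Background}

What can be said about an arbitrary word? The basic result goes back to 1983.

\begin{thm}[Borel \cite{Borel}]
A nontrivial word map on a connected semisimple group is dominant.
\end{thm}

This does not say which elements are values, or how the values are distributed. Shalev \cite{Shalev} asked which words are almost uniform on finite simple groups. He also conjectured that a word which is not a proper power is surjective on the finite simple groups of large enough rank. See \cite{BGK} for these problems, and \cite{GKP} for the corresponding questions on algebraic groups.

Garion and Shalev \cite{GS} proved that the commutator is almost uniform. Bandman and Kunyavskii \cite{BK} gave a criterion for $\SL_2$ in terms of the trace polynomial of the word. The closest earlier work is that of Larsen, Shalev and Tiep, who showed that almost uniformity in bounded rank is governed by geometric irreducibility of the generic fibre, and who proved the following.

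\begin{thm}[\cite{LST}]
If $w_1$ and $w_2$ are nontrivial words in disjoint sets of variables, then $w_1w_2$ is almost uniform on finite simple groups.
\end{thm}

Their argument uses the fact that the distribution of $w_1w_2$ is a convolution. A general word has no such structure. Schneider and Thom \cite{ST} showed that in large rank the image of any nontrivial word is dense in a normalized rank metric, but this gives approximate solutions only. To our knowledge, neither part of Theorem \ref{thm:main} was known for all words that are not proper powers.

A similar point of view appears in a different subject. Kantarc\i{} O\u{g}uz, \"Ozel and Ravichandran \cite{KOR} study circular fences and chainlink posets by cutting them into oriented pieces. Each up step, down step or box gets a matrix, gluing pieces end to end multiplies the matrices, and closing the circle takes the trace. Everything is then decided by characteristic polynomials. Our construction resembles this scheme. A cyclic word is a circular object with a matrix at each step. We glue oriented pieces so that one strand of the word takes $k$ up steps and then $k$ down steps, while the strands crossing it do the reverse. The heights cancel when the circle is closed. They do, however, allow us to perturb a generator so that just \emph{one} of its occurrences in $w$ is affected in the limit.

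Other ingredients also have precedents. Monomial matrices are used to solve word equations in \cite{ET,ST}. Passing to a generator of exponent sum zero is Magnus's device from the theory of one-relator groups, and singling out an extreme strand is in the spirit of the stackings of Louder and Wilton \cite{LW}. Lemma \ref{lem:bruhat} is a weak form of the cross-section theorem of He and Lusztig \cite{HL}, for which we give a direct proof.

Section \ref{sec:links} is purely combinatorial. Section \ref{sec:matrix} turns it into matrices, and Section \ref{sec:proofs} proves the results above.

\section{Links and Height Functions}\label{sec:links}

All our statements are unchanged by automorphisms of $F_r$ and by discarding unused variables. They are trivial if $w$ belongs to a basis, so we assume from now on that it does not. A smallest free factor containing $w$ then has rank at least $2$, and we replace $F_r$ by it. After an automorphism some generator $b$ has exponent sum zero. By minimality $b$ occurs in the cyclically reduced form of $w$, say $k\geq1$ times with each sign. Write this form as
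\[ w=y_L\cdots y_2y_1, \]
with indices in $\Z/L$. As $w$ is not a proper power, its lexicographically least rotation is a Lyndon word. We may therefore assume that $w$ is \emph{unbordered}: no proper nonempty prefix of $w$ is also a suffix. Inverting a generator if necessary, we also assume that $a=y_1$ is a generator.

A \emph{labelled graph} is a set $V$ with a partial injection $v\mapsto xv$ for each generator $x$. We draw an edge from $v$ to $xv$. It is \emph{complete} if these maps are permutations, so that $F_r$ acts on $V$. A \emph{state} is a pair $(v,i)\in V\times\Z/L$, and $i$ is its \emph{position}. A \emph{step} goes from $(v,i-1)$ to $(y_iv,i)$, when this is defined, and crosses an edge forwards or backwards. Every state has at most one successor and at most one predecessor. A \emph{strand} is a sequence of consecutive steps. Its underlying path never backtracks.

\begin{lemma}\label{lem:overlap}
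If two strands run along the same path of $L$ edges, in either direction, then they pass through the same states along it.
\end{lemma}

\begin{proof}
Each reads a rotation of $w$. Opposite directions would make $w$ conjugate to $w^{-1}$, which is impossible in a free group. Different positions would make $w$ equal to a nontrivial rotation of itself, and hence a proper power.
\end{proof}

\begin{defn}
A \emph{height function} is a map $H\colon V\times\Z/L\to\Z$ for which there are edge weights $\phi(e)\in\Z$ such that every step crossing $e$ forwards changes $H$ by $\phi(e)$, and every step crossing it backwards changes $H$ by $-\phi(e)$. We write
\[ H_i=H(\cdot,i)\in\Z^V,\qquad \delta_i=H_0-H_i. \]
\end{defn}

\subsection{Stars, blocks and links}

Fix a vertex $o$ of the Cayley tree of $F_r$. For each $i\in\Z/L$ take the strand through $(o,i)$, and cut it off on both sides at a state of position $0$ at distance at least $2L$ from $o$. Call this \emph{thread $i$}. The union of the $L$ threads is a finite tree, which we call a \emph{star}. By Lemma \ref{lem:overlap}, a vertex at distance at least $L$ from $o$ lies on only one thread. In particular the ends of the threads are distinct leaves.

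We \emph{mark} the edge from $o$ to $bo$. Every step across the marked edge lies on a thread. There are $k$ \emph{up threads}, which cross it forwards, and $k$ \emph{down threads}, which cross it backwards.

We \emph{glue} one thread to another by identifying the last vertex of the first with the first vertex of the second. Since $y_1\neq y_L^{-1}$, the result is a labelled graph, and the two threads now form one strand.

\begin{defn}
Take disjoint stars $S,S_0,\ldots,S_{L-1}$. For each $i$, glue end to end the $k$ up threads of $S_i$, then thread $i$ of $S$, then the $k$ down threads of $S_i$. Call this strand \emph{trail $i$}. The resulting graph is a \emph{block}, and the centre of $S$ is its \emph{port}. A \emph{link} consists of three blocks with their trails $0$ glued end to end.
\end{defn}

\begin{lemma}\label{lem:block}
Suppose that a labelled graph contains a block with port $p$. Then it has a height function which vanishes outside the block and at the two ends of trail $0$, and which satisfies, for all $i\neq0$,
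\[ \delta_i(p)=2k,\qquad |\delta_i(v)|\leq 2k-1\quad(v\neq p). \]
\end{lemma}

\begin{proof}
Give weight $1$ to the marked edge of $S_0$, weight $-1$ to the marked edges of $S_1,\ldots,S_{L-1}$, and weight $0$ to all other edges. On each of the $L$ trails let $H$ be the running sum of the signed weights, and let $H=0$ on all other states. Every trail starts and ends at height $0$. A step not on these trails crosses an edge of weight $0$ and joins two states of height $0$. So $H$ is a height function.

Trail $0$ climbs to $k$ and comes back, and the other trails sink to $-k$ and come back. Hence $H(p,0)=k$ and $H(p,i)=-k$ for $i\neq0$.

Suppose that $v\neq p$ and $|\delta_i(v)|=2k$. Then $v$ lies on thread $0$ and on another thread $j$ of $S$, and one of them has position $0$ at $v$. Write $v=fp$ with $f$ a reduced word of length less than $L$. Thread $0$ has position $0$ at $p$ and so not at $v$. Thus it is thread $j$ that has position $0$ at $v$. Reading along thread $0$ shows that $f$ is a suffix of $w$ or of $w^{-1}$. Reading along thread $j$ shows the same for $f^{-1}$. As $f\neq f^{-1}$, one of $f^{\pm1}$ is both a suffix and a prefix of $w$. This is a contradiction.
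\end{proof}

Let $\Lambda$ be a link and $\nu$ its number of vertices. Its three ports occur at position $0$ on a single strand, so they are $p$, $w^{m'}p$ and $w^mp$ for some $0<m'<m$. The vertices $p,wp,\ldots,w^mp$ are distinct, so $m<\nu$. An \emph{arc} of a permutation $\sigma$ will mean a sequence $v,\sigma v,\ldots,\sigma^mv$ of distinct vertices. The arc $p,\ldots,w^mp$ supplied by a link is called a \emph{link arc}.

\subsection{Many links and few cycles}

\begin{prop}\label{prop:cover}
For all large $n$ there is a complete labelled graph on $n$ vertices in which every cycle of $w$ has length greater than $m$, and which contains at least $2\gamma+2$ disjoint links, where $\gamma$ is the number of cycles of $w$.
\end{prop}

\begin{proof}
We first claim that every maximal strand of positive length in $\Lambda$ is finite and has distinct end vertices. The threads chain up into maximal strands whose ends are distinct leaves, and the claim holds for these. Now let a strand visit some vertex twice. It then runs around an embedded circuit. Stars are trees, so the circuit contains a glued vertex, together with the unbranched path of $2L$ edges centred there. The strand therefore shares $L$ consecutive edges with one of the chains of threads, and by Lemma \ref{lem:overlap} it is part of that chain. This proves the claim.

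Add \emph{new} edges to $\Lambda$, without adding vertices, to make it complete. Each cycle of $w$ gives a closed strand, and the new edges crossed by it spell a cyclic word in the free group $F'$ on the new edges. By the claim this word is nonempty and cyclically reduced. Since $F'$ is residually finite and torsion free, it has a finite quotient $Q$ in which all these words have order at least $3\nu$.

Form the cover with vertex set $V(\Lambda)\times Q$ in which an old edge preserves the second coordinate and a new edge multiplies it by its image in $Q$. This cover has $\nu|Q|$ vertices and contains $|Q|$ disjoint links. All cycles of $w$ on it have length at least $3\nu$.

Next choose a finite $2$-group and a finite $3$-group quotient of $F_r$ in which $w$ has order at least $3\nu$. Their orders are coprime. So for large $n$ there is a graph on $n$ vertices which is a disjoint union of copies of the cover above and a bounded number of Cayley graphs of these two groups. It contains $n/\nu-O(1)$ disjoint links, while $\gamma\leq n/(3\nu)$.
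\end{proof}

\section{Transfer Matrices}\label{sec:matrix}

We may assume that the rank $l$ of $G$ exceeds $8$, so that $G$ is classical. Put $n=l+1$ in type $A$ and $n=l$ in types $B$, $C$, $D$. We take $l_0(w)$ so large that Proposition \ref{prop:cover} applies, and fix a graph with vertex set $V$ as given there.

Let $T$ be a maximal torus. In the usual coordinates $(\ep_v)_{v\in V}$, each root has one of the forms $\pm\ep_v\pm\ep_{v'}$, $\pm\ep_v$ or $\pm2\ep_v$, and the Weyl group $W$ contains the permutations of $V$. Write $U_\theta$ for the root subgroup and $s_\theta$ for the reflection of a root $\theta$. For $h\in\Z^V$ there is a unique cocharacter $\lambda_h$ of $T$ with
\[ \theta(\lambda_h(t))=t^{2n\langle\theta,h\rangle}\quad\text{for all roots }\theta; \]
the factor $2n$ puts it in the coroot lattice. For each generator $x$ choose $\dot x\in N(T)$ representing the permutation $x$ of $V$, and use the inverse of $\dot x$ for the letter $x^{-1}$. Put $\dot w=\dot y_L\cdots\dot y_1$.

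\subsection{Perturbing a single occurrence}

\begin{defn}
A closed subvariety $Z\subset G$ is \emph{reachable} if there is a morphism $X\colon\mathbb G_m\times Z\to G^r$ such that $w(X(t,z))$ extends to a morphism $\A^1\times Z\to G$ which equals $z$ at $t=0$.
\end{defn}

Conjugates and closed subvarieties of reachable varieties are reachable.

A \emph{port sequence} is a sequence $\eta=(\eta_1,\ldots,\eta_d)$ with $\eta_j=\pm\ep_{p_j}$, where the $p_j$ are distinct ports of our links. Let $\Phi(\eta)$ be the set of roots $\theta$ for which $\langle\theta,\eta_1\rangle,\ldots,\langle\theta,\eta_d\rangle$ are not all zero and the first nonzero one is positive. The product $U(\eta)$ of the $U_\theta$ with $\theta\in\Phi(\eta)$ is a unipotent subgroup.

\begin{prop}\label{prop:reach}
For every port sequence $\eta$, the coset $U(\eta)\dot w$ is reachable.
\end{prop}

\begin{proof}
Let $H^{(j)}$ be the height function of Lemma \ref{lem:block} for the port $p_j$. These functions are supported on disjoint sets of vertices. Choose $M$ with $(2k-1)(M+d)<2kM$, and put
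\[ H=\sum_j\pm(M+d-j)H^{(j)}, \]
with the signs of the $\eta_j$. For $i\neq0$, the numbers $\langle\eta_j,\delta_i\rangle=2k(M+d-j)$ decrease strictly with $j$. They all exceed $|\delta_i(v)|$ for $v\notin\{p_1,\ldots,p_d\}$. In view of the shape of the roots,
\begin{equation}\label{eq:positive}
\langle\theta,\delta_i\rangle>0\qquad\text{for all }\theta\in\Phi(\eta)\text{ and }i\neq0 .
\end{equation}

Let $\phi_x(v)$ be the weight for $H$ of the edge from $v$ to $xv$. Put $x(t)=\dot x\,\lambda_{\phi_x}(t)$ and $D_i=\lambda_{H_i}(t)$. The definition of a height function says that the matrix of the $i$-th letter, whether it is a generator or an inverse, is
\[ y_i(t)=D_i\,\dot y_i\,D_{i-1}^{-1}. \]
Given $u\in U(\eta)$, replace $a(t)$ by $a(t)D_0uD_0^{-1}$, keep the other generators, and conjugate the whole tuple by $D_0^{-1}$. Since $D_L=D_0$, the value of $w$ becomes
\[ \dot y_L\,u_{L-1}\,\dot y_{L-1}\cdots u_1\,\dot y_1\,u,\qquad u_i=\lambda_{\delta_i}(t)\,u^{e_i}\,\lambda_{\delta_i}(t)^{-1}. \]
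Here $e_i=1$ if $y_{i+1}=a$, $e_i=-1$ if $y_i=a^{-1}$, and $e_i=0$ otherwise. By \eqref{eq:positive}, each $u_i$ is polynomial in $(t,u)$ and equals $1$ at $t=0$. So $\dot wU(\eta)$ is reachable, and so is its conjugate $U(\eta)\dot w$.
\end{proof}

\subsection{Trading a link for a reflection}

\begin{lemma}\label{lem:move}
Let $g\in N(T)$ represent a permutation $\sigma$ of $V$. Let $I=(v_0,\ldots,v_m)$ and $J=(v'_0,\ldots,v'_m)$ be disjoint arcs of $\sigma$, where $I$ is a link arc. Let $\eta$ be a port sequence with no port in $I\cup J$, and put
\[ \eta^+=(\eta,\ \ep_{v_0},\ -\ep_{v_{m'}},\ \ep_{v_m}). \]
Let $\theta=\ep_{v_m}\pm\ep_{v'_m}$ be a root. If $U(\eta^+)g$ is reachable, then $U(\eta)g'$ is reachable for some $g'\in N(T)$ representing $s_\theta\sigma$.
\end{lemma}

\begin{proof}
Put $\theta_i=\ep_{v_i}\pm\ep_{v_i'}$, with the sign of $\theta$, and $G_i=\langle U_{\theta_i},U_{-\theta_i}\rangle$. These groups commute with each other, because the $\theta_i$ have disjoint supports. They normalize $U(\eta)$, because the $\theta_i$ are orthogonal to $\eta$. Also $gG_ig^{-1}=G_{i+1}$ for $i<m$.

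Let $A=A_0\cdots A_m$ with $A_i\in G_i$. Then
\[ A_0^{-1}(Ag)A_0=A_1\cdots A_m\,(gA_0g^{-1})\,g, \]
so conjugation moves the factor in $G_0$ into $G_1$. Repeating this shows that $U(\eta)Ag$ is conjugate to $U(\eta)A'g$, where
\[ A'=A_m\,(gA_{m-1}g^{-1})\cdots(g^mA_0g^{-m})\in G_m . \]
Take $A_0\in U_{\theta_0}$, $A_{m'}\in U_{-\theta_{m'}}$, $A_m\in U_{\theta_m}$, and all other $A_i=1$. Then $U(\eta)A\subset U(\eta^+)$, while $A'$ is an arbitrary element of $U_\theta U_{-\theta}U_\theta$. This set contains a representative of $s_\theta$.
\end{proof}

\begin{prop}\label{prop:cycles}
After renumbering the coordinates, and changing some of their signs outside type $A$, there is $g\in N(T)$, with image $\sigma\in W$, such that the following holds.
\begin{enumerate}
\item In type $A$, $\sigma$ is the cycle $\ep_1\mapsto\cdots\mapsto\ep_n\mapsto\ep_1$, and $U(\ep_1)g$ is reachable.
\item In types $B$, $C$, $D$, there is $f<n$ such that $\sigma$ acts by
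\[ \ep_1\mapsto\cdots\mapsto\ep_f\mapsto-\ep_1,\qquad \ep_{f+1}\mapsto\cdots\mapsto\ep_n\mapsto-\ep_{f+1}, \]
and $U(\ep_1,\ep_{f+1})g$ is reachable.
\end{enumerate}
\end{prop}

\begin{proof}
We first plan a sequence of moves in $W$. Start from the permutation $\sigma=w$, with all link arcs \emph{unused}. While $\sigma$ has more than one cycle, pick an unused link arc $I$ and a cycle not containing it. If that cycle contains an unused link arc, let $J$ be one. Otherwise let $J$ be any arc in it. Declare $I$ and $J$ used, and replace $\sigma$ by $s_\theta\sigma$ with $\theta=\ep_{v_m}-\ep_{v'_m}$. This merges the two cycles. It changes $\sigma$ only at $v_{m-1}$ and $v'_{m-1}$, so unused link arcs are still arcs.

After $\gamma-1$ moves we have one cycle and at least four unused link arcs, say $I_1,I_2,I_3,I_4$ in cyclic order. In type $A$ we stop, and let $\eta=(\ep_p)$ for a port $p$ of $I_2$. In the other types we make one more move, with $I=I_1$, $J=I_3$ and $\theta=\ep_{v_m}+\ep_{v'_m}$. This produces two cycles with one sign change each, one containing $I_2$ and the other $I_4$. We let $\eta=(\ep_p,\ep_{p'})$ for ports $p$ of $I_2$ and $p'$ of $I_4$.

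Now append to $\eta$ the triples of signed ports of the arcs $I$ of all the moves, in reverse order of time. Apply Proposition \ref{prop:reach} to this long sequence, and then Lemma \ref{lem:move} once for each move. The hypothesis of the lemma holds because at each move $I\cup J$ is disjoint from the link arcs that remain unused. Finally take $\ep_p,\sigma\ep_p,\ldots$, followed in case (2) by $\ep_{p'},\sigma\ep_{p'},\ldots$, as the new coordinates.
\end{proof}

\subsection{Degeneration to the cross-section}

Let $B$ be the standard Borel subgroup for the new coordinates, so that a root is positive if its first nonzero coordinate is. Let $\alpha_1,\ldots,\alpha_l$ be the simple roots in the usual order, with reflections $s_i$, and let $\dot c$ be any representative of $c=s_1\cdots s_l$. The roots $\beta_i=s_1\cdots s_{i-1}\alpha_i$ are $\ep_1-\ep_{i+1}$ for $i<n$, and $\beta_n$ is $\ep_1$, $2\ep_1$ or $\ep_1+\ep_n$ in type $B$, $C$ or $D$. Hence
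\[ \Sigma=U_{\beta_1}\cdots U_{\beta_l}\cong\A^l \]
is contained in $U(\ep_1)$. Let $\chi\colon G\to\A^l$ be given by the fundamental characters. For $\SL_n$ this is the characteristic polynomial, and $\Sigma\dot c$ consists of rescaled companion matrices.

\begin{thm}[Steinberg \cite{Steinberg}]\label{thm:steinberg}
The elements of $\Sigma\dot c$ are regular, and $\chi$ maps $\Sigma\dot c$ isomorphically onto $\A^l$. Over an algebraically closed field, regular elements with the same value of $\chi$ are conjugate. The irregular elements form a closed set of codimension $3$.
\end{thm}

\begin{lemma}\label{lem:bruhat}
Let $U(\eta)g$ be the reachable coset of Proposition \ref{prop:cycles}. For a suitable $\dot c$ there are points $h$ of $B$ and $z$ of $U(\eta)$ over $K((t))$ such that $hzgh^{-1}$ lies in $G(K[[t]])$ and reduces to $\dot c$ modulo $t$.
\end{lemma}

\begin{proof}
In type $A$ we have $\sigma=c$, so take $\dot c=g$ and $h=z=1$.

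In the other types, put $U'=U(\eta)\cap B$. We claim that the $B$-conjugates of $U'g$ are dense in $BgB$. Since $\sigma$ fixes no nonzero vector, the map $\tau\mapsto\tau g\tau^{-1}g^{-1}$ is surjective on $T$. So we may replace $U'g$ by $U'Tg$. Consider the map $(h,z)\mapsto hzgh^{-1}g^{-1}$ on $B\times U'T$, and let $\mathfrak m$ be the image of its differential at $(1,1)$. Then $\mathfrak m$ contains the Lie algebra of $U'T$, and all $Y-\Ad(g)Y$ with $Y\in\mathfrak b$. In particular, for $\theta>0$,
\[ \mathfrak g_\theta\subset\mathfrak m\quad\Longrightarrow\quad\mathfrak g_{\sigma\theta}\subset\mathfrak m . \]

If the first nonzero coordinate of a positive root $\theta$ has index other than $1$ and $f+1$, then $\sigma^{-1}\theta$ is positive. So every positive root $\theta$ with $\sigma^{-1}\theta<0$ is a root of $U'$. Every $\sigma$-orbit of roots sums to zero, and so contains a negative root. Following each run of positive roots in an orbit from its beginning, we get $\mathfrak m\supset\mathfrak b+\Ad(g)\mathfrak b$. This space has dimension $\dim BgB$, which proves the claim.

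Next, $\sigma^{-1}\ep_1=-\ep_f$. The shortest element of $W$ taking $\ep_1$ to $-\ep_f$ has the reduced expression
\[ s_f\cdots s_{n-1}\cdot s_n\cdots s_1\quad(\text{types }B,C),\qquad s_f\cdots s_{n-2}\cdot s_n\cdots s_1\quad(\text{type }D). \]
It is the minimal element in the coset of $\sigma^{-1}$ modulo the stabilizer of $\ep_1$. Hence $c^{-1}\leq\sigma^{-1}$ in the Bruhat order, so $c\leq\sigma$, and $\dot c$ lies in the closure of $BgB$. By the claim, $\dot c$ lies in the closure of the image of $B\times U'$ under $(h,z)\mapsto hzgh^{-1}$. It is therefore the limit of the image of some $K((t))$-point.
\end{proof}

\begin{thm}\label{thm:degenerate}
There is a morphism $X'\colon\Sigma\to G^r$ over $K((t))$ such that $w\circ X'$ is defined over $K[[t]]$ and
\[ w(X'(u))\equiv u\dot c\pmod t . \]
\end{thm}

\begin{proof}
Let $X$ exhibit $U(\eta)g$ as reachable, and take $h,z$ from Lemma \ref{lem:bruhat}. As $B$ normalizes $U(\ep_1)$, we have $h^{-1}uhz\in U(\eta)$ for $u\in\Sigma$. Put
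\[ X'(u)=h\,X\bigl(t^N,\;h^{-1}uhzg\bigr)\,h^{-1}. \]
The map $w\circ X$ is polynomial in its first argument. So, in a fixed matrix realization of $G$,
\[ w(X'(u))=u\,hzgh^{-1}+O(t^{N-C}) \]
as polynomials in the coordinates of $u$, where $C$ does not depend on $N$. Take $N>C$.
\end{proof}

\section{Irreducibility and Equidistribution}\label{sec:proofs}

\begin{lemma}\label{lem:hensel}
Let $E\supset K$ be a field and let $g\in G(E)$ be regular. There is $x\in G(E((t)))^r$ such that $w(x)$ is conjugate to $g$ over the algebraic closure of $E((t))$.
\end{lemma}

\begin{proof}
By Theorems \ref{thm:steinberg} and \ref{thm:degenerate}, $\chi\circ w\circ X'$ is a polynomial map over $K[[t]]$ whose reduction is an isomorphism $\Sigma\to\A^l$. Hensel's lemma gives $u\in\Sigma(E[[t]])$ such that $x=X'(u)$ satisfies $\chi(w(x))=\chi(g)$. The reduction of $w(x)$ is regular, and regularity is an open condition, so $w(x)$ is regular. Now apply Theorem \ref{thm:steinberg}.
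\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (2), take $E=K$ in Lemma \ref{lem:hensel}. The equation $w(x)=g$ then has a solution over an extension of $K$, and hence over $K$ by the Nullstellensatz.

For (1), let $E=K(G)$ and let $g\in G(E)$ be the generic point. Its centralizer is a maximal torus. Take $x$ from Lemma \ref{lem:hensel}. The elements conjugating $w(x)$ to $g$ form a scheme over $E((t))$ which is geometrically a coset of this torus, and so is geometrically irreducible. Let $E'$ be the residue field of its generic point. Then $E((t))$ is separably closed in $E'$. As $E$ is algebraically closed in $E((t))$, it follows that $E$ is separably closed in $E'$. By construction, $g$ is a value of $w$ on $G(E')$.

Let $R=K[G^r]\otimes_{K[G]}E$ be the coordinate ring of the generic fibre. We have just found an $E$-algebra homomorphism $R\to E'$. Thus $R$ is a nonzero localization of $K[G^r]$, and so is an integrally closed domain with fraction field $K(G^r)$. Suppose that $\xi\in K(G^r)$ is separable algebraic over $E$. Then $\xi\in R$, and its image in $E'$ is a root of its minimal polynomial. This root lies in $E$, so $\xi\in E$. Hence $E$ is separably closed in the function field of the generic fibre, which is the criterion for geometric irreducibility.
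\end{proof}

The passage to finite groups is the Lang--Weil argument used in \cite{LST}.

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
Fix the root system. Let $\mathcal G$ be the simply connected Chevalley scheme over $\Z$, of relative dimension $d$. Call a point of $\mathcal G$ \emph{good} if the fibre of $w$ over it is geometrically irreducible of dimension $(r-1)d$. The good points form a constructible set \cite[9.2.6, 9.7.7]{EGA}. By Theorem \ref{thm:main} this set contains the generic point in every characteristic. So in each characteristic the bad points lie in a proper closed subset, whose degree is bounded in terms of $w$ and $l$.

The group $G$ becomes isomorphic to $\mathcal G$ over $\F_{q^2}$. By restriction of scalars, $G$ and the fibres of $w$ are cut out over $\F_q$ by boundedly many equations of bounded degree. Hence $G(\F_q)$ has $O(q^{d-1})$ bad points. The Lang--Weil estimate \cite{LangWeil} gives
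\[ P_w(g)=\frac{1+O(q^{-1/2})}{|G(\F_q)|} \]
uniformly for good $g$. The good points thus contribute $O(q^{-1/2})$ to $d_w$. They also carry all but $O(q^{-1/2})$ of both distributions, so the bad points contribute $O(q^{-1/2})$ as well. Passing to a quotient group does not increase $d_w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SL}]
In type $A$ all choices in Section \ref{sec:matrix} can be made over the prime field, and the coefficients of the characteristic polynomial are coordinates on $\Sigma\dot c$ over that field. So for any field $E$ and any regular $g\in\SL_n(E)$, the proof of Lemma \ref{lem:hensel} gives a regular value of $w$ over $E((t))$ with the characteristic polynomial of $g$. The two matrices are conjugate in $\mathrm{GL}_n(E((t)))$. Hence $g$ is a value of $w$ on $\SL_n(E((t)))$.

A large field $E$ is existentially closed in $E((t))$, and local fields and pseudo algebraically closed fields are large \cite{Pop}. This proves the statement for such fields. Infinite ultraproducts of finite fields are pseudo algebraically closed \cite{Ax}. For fixed $w$ and $n$ the statement is a first order sentence, so it holds in all but finitely many finite fields.
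\end{proof}

\section{Remarks and further work}

Some natural problems lie outside the reach of the construction.

\begin{itemize}
\item \textbf{Small rank:} Our bound $l_0(w)$ depends on the word, since the links have to fit among the coordinates. For each word this leaves finitely many root systems untreated. We do not know whether Theorem \ref{thm:main}(1) holds for all of them, even for $\SL_2$.
\item \textbf{Irregular elements:} We kept only one or two ports at the end of Proposition \ref{prop:cycles}, although a positive proportion of the vertices are ports. Keeping more should produce values with larger eigenspaces. Elements close to the centre appear to need another idea.
\item \textbf{Small fields:} Corollaries \ref{cor:uniform} and \ref{cor:SL} require $q$ to be large in terms of the rank. We prove nothing about fixed $q$ and growing rank, and we do not prove Shalev's surjectivity conjecture itself.
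\end{itemize}

\end{document}
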